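\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ok}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Res}{\mathrm{Res}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\title{Degeneracy loci of log symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bondal conjectured that the locus where a Poisson structure on a Fano
manifold $X$ has rank at most $2k$ has dimension at least $2k+1$
whenever $2k<\dim X$. We prove this, in every dimension and for every
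$k$, for log symplectic structures, with no restriction on the
singularities of the degeneracy divisor. The same bound holds for the
nonempty degeneracy loci of any projective log symplectic manifold. We
show that a minimal Poisson subvariety carries an invariant
pluricanonical form, and use this form to localize a positive Chern
number to a residue current on the boundary of the subvariety.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a connected complex projective manifold of dimension $n$ and
let $\pi$ be a holomorphic Poisson structure on $X$. The
\emph{degeneracy loci} of $\pi$ are the algebraic sets
\[
 D_{2k}(X)=\{x\in X : \operatorname{rank}\pi_x\le 2k\}=\{\pi^{k+1}=0\}.
\]
For an arbitrary bivector field such a set has expected codimension
$\binom{n-2k}{2}$, so one would expect most of them to be empty. Bondal
\cite{Bon} conjectured that if $X$ is Fano, then nevertheless
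\begin{equation}\label{eq:bondal}
 \dim D_{2k}(X)\ge 2k+1\quad\text{ for }\quad 0\le 2k<n.
\end{equation}
Here the dimension of an algebraic set is the largest dimension of a
component, and $\dim\emptyset=-\infty$. The conjecture is known for
$n\le5$ by \cite{Pol,GP,DPPT2}.

The structure $\pi$ is \emph{log symplectic} if $n=2p$ and the
anticanonical section $\pi^p$ is nonzero and has a reduced zero divisor.
This divisor is not required to have normal crossings, or to be log
canonical. In this paper we prove Bondal's conjecture for all log
symplectic structures.

\begin{theorem}\label{thm:fano}
Let $X$ be a Fano manifold with a log symplectic Poisson structure. Then
\eqref{eq:bondal} holds. More precisely,
\[
 \dim\big(Z\cap D_{2k}(X)\big)\ge 2k+1
\]
for every closed Poisson subvariety $Z\subseteq X$ that is not contained
in $D_{2k}(X)$.
\end{theorem}

The bound is sharp for all even $n$ and all $k$, see
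Example~\ref{ex:toric}. One can take for $Z$ the Zariski closure of any
symplectic leaf of dimension greater than $2k$.

The proof adapts a construction of L\"ark\"ang and Wulcan \cite{LW}.
They start from a reason for a Chern class to vanish outside a
subvariety, cut it off near the subvariety, and pass to the limit. The
result is a residue current that represents the class, has support on
the subvariety, and is zero if the subvariety is too small. In our
setting this takes the following form. Let $\kappa>0$ be a Chern form of
an ample line bundle on $X$. Let $Y\subseteq X$ be a Poisson subvariety
that is smooth and of rank $2r>0$ outside an algebraic subset $W$, and
suppose that $Y\setminus W$ has a volume form $\Omega$ that is invariant
under Hamiltonian flows. The contraction $\theta$ of $\Omega$ with
$\pi^r$ is a closed form of degree $q=\dim Y-2r$. If $X$ is Fano, the
contraction of $\kappa^{2r}$ with $\pi^r$ equals $\dbar\beta$ for a
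smooth form $\beta$ on $X$. Given cut-off functions $\chi_\epsilon$ that
vanish near $W$ and tend to $1$ outside $W$, the forms
\begin{equation}\label{eq:Ceps}
 c_\epsilon=i^{q^2}\Big(\kappa^{2r}\wedge\theta\wedge\bar\theta
 -\dbar\big(\chi_\epsilon\,\beta\wedge\Omega\wedge\bar\theta\big)\Big)
\end{equation}
vanish where $\chi_\epsilon\equiv1$, and their integral over $Y$ is
positive and independent of $\epsilon$. We show that they would tend to
zero as currents if $\dim W\le 2r-2$.

\begin{example}\label{ex:divisor}
Let $X$ be Fano of dimension $2r$, and assume that $\pi^r\not\equiv0$,
with zero divisor $D$. Take $Y=X$ and let $\Omega$ be the inverse of
$\pi^r$, so that $\theta=1$. Let $\kappa$ be the Chern form of a
positively curved metric on $K_X^{-1}$ and put
$b=(i/2\boldsymbol\pi)\,\partial\log|\pi^r|^2$, where $\boldsymbol\pi$
is the usual constant. There is a smooth form $\beta$ with
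$\beta\wedge\Omega=b\wedge\kappa^{2r-1}$, and with this choice
\[
 c_\epsilon=\big(\kappa-d(\chi_\epsilon b)\big)\wedge\kappa^{2r-1}.
\]
The first factor is the Chern form of a connection for which $\pi^r$ is
parallel where $\chi_\epsilon\equiv1$. These are the connections that
\cite{LW} associates with a divisor, and by the Poincar\'e--Lelong
formula $c_\epsilon\to[D]\wedge\kappa^{2r-1}$.
\end{example}

The main difficulty is to find $Y$ and $\Omega$ inside the deeper
degeneracy loci, since these may have large dimension and be foliated by
transcendental leaves. Our next result provides them. We call a normal
Poisson variety \emph{log symplectic} if its smooth locus is, and we
call a locally closed Poisson subvariety \emph{minimal} if it has no
nonempty proper Zariski closed Poisson subset.

\begin{theorem}\label{thm:volume}
Let $Y$ be a minimal locally closed Poisson subvariety of a log
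symplectic variety. Then $Y$ is smooth, its Poisson structure has
constant rank, and for some $m\ge1$ the bundle $K_Y^{\otimes m}$ has a
nowhere vanishing regular section that is invariant under all local
Hamiltonian flows.
\end{theorem}

No compactness is assumed here. This allows us to prove
Theorem~\ref{thm:fano} in a more general form.

\begin{theorem}\label{thm:general}
Let $(X,\pi)$ be a projective Poisson manifold, let $Z$ be a closed
Poisson subvariety of a log symplectic variety, and let $g:Z\to X$ be a
finite Poisson morphism. Assume that $D_{2k}(Z)\ne Z$, where $k\ge0$.
Then at least one of the following holds:
\begin{enumerate}
\item[(i)] $\dim D_{2k}(Z)\ge 2k+1$, and hence $\dim D_{2k}(X)\ge2k+1$;
\item[(ii)] for some $r>k$ there is a holomorphic $2r$-form $\sigma$ on
$X$ with $\langle\sigma,\pi^r\rangle=1$, and hence $D_{2k}(X)=\emptyset$
and $H^0(X,\Omega^2_X)\ne0$.
\end{enumerate}
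\end{theorem}

Beauville \cite[Conjecture~5]{Bea} suggested that the Fano assumption in
Bondal's conjecture can be replaced by the assumption that the locus in
question is nonempty. He states this for the strata of constant rank. We
obtain the corresponding statement for the closed loci $D_{2k}$, also
for some Poisson structures that are nowhere symplectic.

\begin{corollary}\label{cor:classes}
Let $(X,\pi)$ be a projective Poisson manifold of dimension $n$ and
generic rank $2p$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\pi$ is log symplectic;
\item[(b)] there is a finite Poisson morphism to $X$ from a log
symplectic variety of dimension $2p$;
\item[(c)] there are commuting Poisson vector fields
$\xi_1,\dots,\xi_{n-2p}$ on $X$ such that the section
$\xi_1\wedge\dots\wedge\xi_{n-2p}\wedge\pi^p$ is nonzero and has a
reduced zero divisor.
\end{enumerate}
Then, for $0\le 2k<n$, the locus $D_{2k}(X)$ is either empty or of
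dimension at least $2k+1$. It is nonempty if $H^0(X,\Omega^2_X)=0$.
\end{corollary}

\begin{corollary}\label{cor:families}
Consider a smooth projective family of Fano Poisson manifolds over an
irreducible variety. If one fibre is log symplectic, then every fibre
satisfies \eqref{eq:bondal}.
\end{corollary}

\begin{remark}
We do not prove Bondal's conjecture for arbitrary Poisson structures.
Theorem~\ref{thm:volume} fails if the degeneracy divisor is allowed to
have a double component, see Example~\ref{ex:airy}.
\end{remark}

Most earlier results on \eqref{eq:bondal} concern the largest degeneracy
loci. Polishchuk \cite{Pol}, see also \cite{Bea}, used Bott's vanishing
theorem to treat the first locus on which the rank drops. Gualtieri and
Pym \cite{GP} introduced residues of Poisson modules and proved the
bound for $D_{2p-4}$ when $n=2p$. Druel, Pereira, Pym, and Touzet
\cite{DPPT2} recently proved it for $D_{2p-4}$ when $n=2p+1$. Aza
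\cite{Aza} showed that if $D_{2k-2}\neq D_{2k}$, then at least one of
these two loci satisfies the bound. For a log symplectic Fano manifold
of dimension $2p$ these results give \eqref{eq:bondal} for $k=p-1$ and
$k=p-2$, whereas Theorem~\ref{thm:fano} gives it for all $k$. For
results on Beauville's version of the conjecture we refer to
\cite[Section~7]{Dru}.

Several of our tools come from other work. The localization in
\cite{LW} has its roots in \cite{BB}. It was applied to singular
foliations by Kaufmann, L\"ark\"ang, and Wulcan \cite{KLW}, who also
deduce lower bounds for the dimension of the singular set. The Dolbeault
class obtained by contracting $\kappa^{2r}$ with $\pi^r$ was used for
compact symplectic leaves in \cite{DPPT1}, following \cite{LPT}. The jet
argument in Section~\ref{sec:volume} is modelled on the study of
infinitesimal homogeneity by Singer \cite{Sin} and Gromov \cite{Gro},
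and is close in spirit to the Galois groupoid of Malgrange \cite{Mal}.

\smallskip

Section~\ref{sec:prelim} collects what we need about Poisson varieties
and residue currents. In Section~\ref{sec:formal} we study formal
Poisson vector fields on a log symplectic variety, and in
Section~\ref{sec:volume} we prove Theorem~\ref{thm:volume}. The limit of
\eqref{eq:Ceps} is the subject of Section~\ref{sec:current}. The
remaining results above are proved in Section~\ref{sec:proofs}, and
Section~\ref{sec:examples} contains two examples.

\section{Poisson varieties and residue currents}\label{sec:prelim}

Varieties are complex algebraic, reduced, and irreducible. The words
open and closed refer to the Zariski topology.

\subsection{Poisson subvarieties}

Let $P$ be a Poisson variety with bracket $\{f,g\}=\pi(df,dg)$. The
\emph{Hamiltonian vector field} of a local holomorphic function $f$ is
$H_f=\{f,\cdot\}$. Its local flow consists of holomorphic maps that
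preserve the bracket. At a point $y\in P$, the bracket defines a skew
form $\pi_y$ on the Zariski cotangent space, and $D_{2k}(P)$ is the set
of points where its rank is at most $2k$.

A closed subset is \emph{Poisson} if its radical ideal $I$ satisfies
$\{I,\Ok_P\}\subseteq I$. Equivalently, it is invariant under all local
Hamiltonian flows. The degeneracy loci and the singular locus are
Poisson, and so are the irreducible components of a Poisson subset, see
\cite{Pol} or \cite[Section~3]{GP}. A locally closed subset is called
Poisson if it is a Poisson subset of some open set; its closure is then
Poisson. A Poisson subvariety $Y$ inherits a bracket, and
$D_{2k}(Y)=Y\cap D_{2k}(P)$.

We will use minimality in the following way: if $Y$ is minimal, then a
nonempty closed subset of $Y$ that is invariant under the local
Hamiltonian flows of $P$ equals $Y$. In particular, $Y$ is smooth and
its bracket has constant rank.

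\subsection{Residue currents}\label{ssec:res}

Let $M$ be a compact complex manifold and let $E$ be a simple normal
crossing divisor, possibly empty. Let $s$ be a section of $\Ok(E)$ that
defines $E$, and fix a Hermitian metric on $\Ok(E)$. Choose a smooth
function $\chi:[0,\infty)\to[0,1]$ that is $0$ near $0$ and $1$ near
$\infty$, and put $\chi_\epsilon=\chi(|s|^2/\epsilon)$. If $f$ is a
local holomorphic function with zeros in $E$, then
\begin{equation}\label{eq:pv}
 \lim_{\epsilon\to0}\frac{\chi_\epsilon}{f}=[1/f]
 \quad\text{ and }\quad
 \lim_{\epsilon\to0}\frac{\dbar\chi_\epsilon}{f}=\dbar[1/f],
\end{equation}
where $[1/f]$ is the principal value current, see \cite{AW18} or
\cite[Section~2.1]{LW}. The next lemma is a version of the dimension
principle of Andersson and Wulcan \cite{AW10}. We include the short
proof.

\begin{lemma}\label{lem:dimprinciple}
Let $\Omega$ be a meromorphic form on $M$ with poles in $E$. Then
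\[
 R=\lim_{\epsilon\to0}\dbar\chi_\epsilon\wedge\Omega
\]
exists, has support on $E$, and is independent of $\chi$ and the metric.
If $h:M\to X$ is a holomorphic map to a complex manifold and $\beta$ is
a smooth $(0,\ell)$-form on $X$ with $\ell>\dim h(E)$, then
$h^*\beta\wedge R=0$.
\end{lemma}

\begin{proof}
In suitable local coordinates $\Omega=z^{-a}\Omega_0$, where $\Omega_0$
is holomorphic and $a_j>0$ only if $\{z_j=0\}\subseteq E$. By
\eqref{eq:pv}, $R=\dbar[1/z^a]\wedge\Omega_0$, which proves the first
statement. The current $[1/z^a]$ is the tensor product of the currents
$[1/z_j^{a_j}]$. Thus $R=\sum_{a_j>0}R_j$, where $R_j$ contains the
factor $\dbar[1/z_j^{a_j}]$ and is therefore annihilated by $\bar z_j$
and by $d\bar z_j$.

Locally on $X$, the form $\beta$ is a sum of smooth functions times
forms $\bar\eta$, where $\eta$ is a holomorphic $\ell$-form. Since
$\ell>\dim h(E)$, the pullback of $\eta$ to $\{z_j=0\}$ vanishes if
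$a_j>0$. Hence $h^*\eta=z_j\eta_1+dz_j\wedge\eta_2$ with $\eta_1,\eta_2$
holomorphic, and so $h^*\bar\eta\wedge R_j=0$.
\end{proof}

\subsection{Extension of holomorphic forms}

We will use the following theorem of Flenner \cite{Fle}.

\begin{theorem}\label{thm:flenner}
Let $Y$ be a normal variety whose singular locus has codimension at
least $q+2$, and let $M\to Y$ be a resolution of singularities. Then
every regular $q$-form on the smooth locus of $Y$ extends to a regular
$q$-form on $M$.
\end{theorem}

\section{Formal Poisson vector fields}\label{sec:formal}

On a symplectic manifold, the commutator of two symplectic vector fields
is Hamiltonian. We show that this remains true for formal vector fields
at every point of a log symplectic variety. This is the only place where
the reducedness of the degeneracy divisor is used.

Let $P$ be a log symplectic variety of dimension $2p$, let $(A,\m)$ be
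its local ring at a closed point, and let $\widehat A$ be the
completion. We recall some standard facts, see
\cite[\S\S30 and 32]{Mat}. The ring $\widehat A$ is a normal domain, and
$\widehat A/\mathfrak q\widehat A$ is reduced for each prime ideal
$\mathfrak q$ of $A$. Every $\C$-linear derivation of $\widehat A$ is
$\m$-adically continuous, so by flatness
\begin{equation}\label{eq:der}
 \Der(\widehat A)=\Hom_A(\Omega^1_A,\widehat A)
 =\Der(A)\otimes_A\widehat A.
\end{equation}
Finally, let $\mathfrak p$ be a prime ideal of height one in
$\widehat A$, and let $z\in\widehat A$ be a uniformizer of the regular
local ring $\widehat A_{\mathfrak p}$. By the Jacobian criterion for
power series rings in characteristic zero, there is a
$\delta\in\Der(\widehat A)$ with $\delta z\notin\mathfrak p$.

The bracket extends by continuity to $\widehat A$. A derivation $\xi$ is
\emph{Poisson} if $\xi\{f,g\}=\{\xi f,g\}+\{f,\xi g\}$ for all $f,g$,
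that is, if $[\xi,H_f]=H_{\xi f}$.

\begin{lemma}\label{lem:abelian}
If $\xi$ and $\eta$ are Poisson derivations of $\widehat A$, then
$[\xi,\eta]=H_h$ for some $h\in\widehat A$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the fraction field of $\widehat A$. By
\eqref{eq:der}, $\mathcal D=\Der(\widehat A)\otimes\mathcal K$ is a
$2p$-dimensional space of derivations of $\mathcal K$. Since $\pi$ is
generically nondegenerate, $\mathcal D$ is spanned by Hamiltonian
derivations. The rational $2$-form inverse to $\pi$ extends to a
$\mathcal K$-bilinear skew form $\omega$ on $\mathcal D$, characterized
by
\begin{equation}\label{eq:omega}
 \omega(\delta,H_f)=\delta f,\qquad \delta\in\mathcal D,\ f\in\mathcal K.
\end{equation}
Each $H_f$ preserves $\omega$; on pairs of Hamiltonian derivations this
is the Jacobi identity. Put $h=\omega(\xi,\eta)\in\mathcal K$. Then
\begin{align*}
 H_hf=-H_f\big(\omega(\xi,\eta)\big)
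 &=-\omega([H_f,\xi],\eta)-\omega(\xi,[H_f,\eta])\\
 &=\omega(H_{\xi f},\eta)+\omega(\xi,H_{\eta f})=[\xi,\eta]f.
\end{align*}

It remains to prove that $h\in\widehat A$. By normality it is enough to
show that $h$ has no pole at a given prime $\mathfrak p$ of height one.
We claim that
\begin{equation}\label{eq:simple}
 \operatorname{ord}_{\mathfrak p}\omega(\delta,\delta')\ge-1
 \quad\text{ for }\quad\delta,\delta'\in\Der(\widehat A).
\end{equation}
By \eqref{eq:der} we may assume that $\delta,\delta'\in\Der(A)$, so that
$\omega(\delta,\delta')$ is a rational function on $P$. By flatness,
$\mathfrak q=\mathfrak p\cap A$ has height at most one. If
$\mathfrak q=0$, then every rational function on $P$ lies in
$\widehat A_{\mathfrak p}$. Otherwise $\mathfrak q$ defines a divisor
that meets the smooth locus of $P$. On the smooth locus, the
coefficients of $\omega$ are regular functions divided by the Pfaffian
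of $\pi$, whose divisor is reduced. Hence $\omega(\delta,\delta')$ has
at most a simple pole at $\mathfrak q$. Since
$\widehat A/\mathfrak q\widehat A$ is reduced, a uniformizer at
$\mathfrak q$ is a uniformizer at $\mathfrak p$. This proves
\eqref{eq:simple}.

Suppose now that $h$ has a pole of order $e\ge1$ at $\mathfrak p$. Let
$z$ be a uniformizer and choose $\delta\in\Der(\widehat A)$ with
$\delta z\notin\mathfrak p$. Then $\delta h$ has a pole of order
$e+1\ge2$. But $\delta h=\omega(\delta,[\xi,\eta])$ by \eqref{eq:omega},
which contradicts \eqref{eq:simple}.
\end{proof}

\section{Invariant volume forms}\label{sec:volume}

In this section we prove Theorem~\ref{thm:volume}. Let $Y$ be a minimal
locally closed Poisson subvariety of a log symplectic variety $P$. After
shrinking $P$ we may assume that $Y$ is closed. We have already noted
that $Y$ is smooth and of constant rank, say $2r$. Fix a point $o\in Y$,
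let $(A,\m)$ be the local ring of $P$ at $o$, and let $I\subset A$ be
the ideal of $Y$.

\subsection{Jets along a minimal subvariety}

Let $N\ge1$. For $y\in Y$, put $J^N_y=\Ok_{P,y}/\m_y^{N+1}$, and
consider the four vector spaces
\begin{equation}\label{eq:spaces}
 J^N_y,\qquad J^{N-1}_y,\qquad \Ok_{Y,y}/\m_y^{N+1}\Ok_{Y,y},\qquad T^*_yY.
\end{equation}
They are the fibres of coherent sheaves on $Y$, namely three sheaves of
principal parts and the cotangent sheaf. Their dimensions are upper
semicontinuous in $y$ and invariant under Hamiltonian flows, and hence
constant by minimality. Since $Y$ is reduced, the four sheaves are
vector bundles.

These bundles are related by algebraic bundle maps: the product
$J^N_y\otimes J^N_y\to J^N_y$, the bracket
$J^N_y\otimes J^N_y\to J^{N-1}_y$, and the natural surjections from
$J^N_y$ to the other three spaces. We call this collection of spaces and
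maps the \emph{$N$-jet at $y$}. An isomorphism between the $N$-jets at
$y$ and $y'$ amounts to an algebra isomorphism $J^N_y\to J^N_{y'}$ that
respects the bracket and the ideal of $Y$. A Hamiltonian flow that takes
$y$ to $y'$ induces such an isomorphism.

Let $G$ be the product of the general linear groups of the spaces
\eqref{eq:spaces} at $y=o$. It acts linearly on the vector space
$\mathcal V$ of all collections of linear maps of the above type between
these spaces. A trivialization of the four bundles over an open set
$U\subseteq Y$ turns the $N$-jets into a morphism $j:U\to\mathcal V$.
The orbit $G\cdot j(y)$ does not depend on the trivialization, and two
$N$-jets are isomorphic precisely when their orbits are equal.

\begin{lemma}\label{lem:homog}
The $N$-jets at all points of $Y$ are isomorphic. Moreover, for $y$ in a
Euclidean neighbourhood of $o$, there are isomorphisms of $N$-jets
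$\phi_y:J^N_o\to J^N_y$ that depend holomorphically on $y$, with
$\phi_o$ the identity.
\end{lemma}

\begin{proof}
Given $y_0\in Y$, the set of $y\in Y$ such that
$j(y)\in\overline{G\cdot j(y_0)}$ is closed, nonempty, and invariant
under Hamiltonian flows. It therefore equals $Y$. Since $y_0$ is
arbitrary, all the orbits $G\cdot j(y)$ have the same closure. An orbit
is open and dense in its closure, so they are all equal.

Choose a trivialization near $o$ that is the identity at $o$. Then $j$
is a morphism to the orbit $G\cdot j(o)$. The orbit map
$G\to G\cdot j(o)$ is a submersion, so it has a local holomorphic
section through the identity. Composing this section with $j$ gives
$\phi_y$.
\end{proof}

\subsection{Infinitesimal symmetries}

Let $\g_N$ be the space of derivations $\xi:A\to A/\m^{N+1}$ that map
$I$ into the image of $I$ and satisfy
\[
 \xi\{f,g\}\equiv\{\xi f,g\}+\{f,\xi g\}\pmod{\m^N}.
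\]
Such a derivation vanishes on $\m^{N+2}$, so $\g_N$ has finite
dimension. The $\g_N$ form an inverse system. An element of the limit
$\g$ extends by continuity to a Poisson derivation of $\widehat A$ that
preserves $I\widehat A$. An inverse system of finite-dimensional vector
spaces satisfies the Mittag-Leffler condition, so we can fix $N$ so
large that
\begin{equation}\label{eq:ML}
 \g_N\text{ and }\g\text{ have the same image in }\g_1.
\end{equation}
An element $\xi$ of $\g$ or $\g_N$ has a value $\xi(o)\in T_oY$. If
$\xi(o)=0$, then $\xi$ induces an endomorphism of
$T_o^*Y=\m/(\m^2+I)$. The value and the endomorphism depend only on the
image of $\xi$ in $\g_1$.

\begin{lemma}\label{lem:transitive}
The evaluation map $\g\to T_oY$ is surjective.
\end{lemma}

\begin{proof}
Given $u\in T_oY$, choose a germ of a holomorphic curve $\gamma$ in $Y$
with $\gamma(0)=o$ and $\gamma'(0)=u$. For $f\in A$ and small $t$, let
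$f_t$ be the class of $f$ in $J^N_{\gamma(t)}$, and put
\[
 \xi f=\frac{d}{dt}\Big|_{t=0}\phi_{\gamma(t)}^{-1}(f_t)\in A/\m^{N+1}.
\]
The map $f\mapsto\phi_{\gamma(t)}^{-1}(f_t)$ respects products, the
ideal of $Y$, and brackets modulo $\m^N$. For $t=0$ it is the natural
projection. Differentiating at $t=0$ we find that $\xi\in\g_N$. The
value of $\phi_{\gamma(t)}^{-1}(f_t)$ at $o$ is $f(\gamma(t))$, so
$\xi(o)=u$. The lemma now follows from \eqref{eq:ML}.
\end{proof}

\begin{lemma}\label{lem:trace}
If $\xi\in\g$ and $\xi(o)=0$, then the endomorphism of $T_o^*Y$ induced
by $\xi$ has trace zero.
\end{lemma}

\begin{proof}
Let $\lambda$ be the transposed endomorphism of $T_oY$. Let
$F\subseteq T_oY$ be the $2r$-dimensional subspace of values of
Hamiltonian vector fields. Given $u\in T_oY$, Lemma~\ref{lem:transitive}
gives $\eta\in\g$ with $\eta(o)=u$. Since $\xi(o)=0$, we have
$\lambda u=-[\xi,\eta](o)$, and this vector lies in $F$ by
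Lemma~\ref{lem:abelian}. Thus $\lambda$ maps $T_oY$ to $F$, and
$\tr\lambda=\tr(\lambda|_F)$.

Evaluating the identity $\xi\{f,g\}=\{\xi f,g\}+\{f,\xi g\}$ at $o$
shows that $\lambda$, acting as a derivation on $\bigwedge T_oY$,
annihilates $\pi_o$. Hence it annihilates $\pi_o^r$, which spans
$\bigwedge^{2r}F$. This means that $\tr(\lambda|_F)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Let $N$ satisfy \eqref{eq:ML}, and let $G_o\subseteq G$ be the
automorphism group of the $N$-jet at $o$. An element of its Lie algebra
is a derivation of $A/\m^{N+1}$ that respects the maximal ideal, the
ideal of $Y$, and the bracket. It defines an element of $\g_N$ that
vanishes at $o$. By \eqref{eq:ML} and Lemma~\ref{lem:trace}, it acts on
$T_o^*Y$ with trace zero. Since $G_o$ is an algebraic group, it follows
that $G_o$ acts on $\det T_o^*Y$ by a character of finite order $m$.

Fix a nonzero $e\in(\det T_o^*Y)^{\otimes m}$. For $y\in Y$, let
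$\Psi(y)$ be the image of $e$ under an isomorphism from the $N$-jet at
$o$ to the $N$-jet at $y$. Such an isomorphism exists by
Lemma~\ref{lem:homog}, and $\Psi(y)$ does not depend on it since $G_o$
fixes $e$. This defines a nowhere vanishing section $\Psi$ of
$K_Y^{\otimes m}$. In a local trivialization it is the composition of
$j:U\to G/G_o$ with the morphism $\tau G_o\mapsto\tau e$, so it is
regular. By construction it is preserved by all isomorphisms of
$N$-jets, and in particular by Hamiltonian flows.
\end{proof}

\section{The Chern current of an invariant volume form}\label{sec:current}

Throughout this section $(X,\pi)$ is a projective Poisson manifold of
dimension $n$, $\kappa>0$ is a Chern form of an ample line bundle $L$ on
$X$, and $1\le r\le n/2$.

\subsection{Contraction of the Chern form}

Write locally $\kappa^{2r}=\sum\eta_\nu\wedge\bar\zeta_\nu$, with
$\eta_\nu$ and $\zeta_\nu$ of bidegree $(2r,0)$, and put
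\[
 a=\sum\langle\eta_\nu,\pi^r\rangle\,\bar\zeta_\nu .
\]
This is a global smooth $(0,2r)$-form on $X$. It is $\dbar$-closed,
since $\kappa$ is $\dbar$-closed and $\pi$ is holomorphic. The following
lemma is a variant of an argument in \cite[Section~2.1]{DPPT1}.

\begin{lemma}\label{lem:hodge}
If $a$ is not $\dbar$-exact, then there is a holomorphic $2r$-form
$\sigma$ on $X$ with $\langle\sigma,\pi^r\rangle=1$.
\end{lemma}

\begin{proof}
By Hodge theory, $a$ is Dolbeault cohomologous to $\bar\sigma$ for a
nonzero holomorphic $2r$-form $\sigma$. Thus
\begin{equation}\label{eq:pairing}
 \int_X\sigma\wedge a\wedge\kappa^{n-2r}
 =\int_X\sigma\wedge\bar\sigma\wedge\kappa^{n-2r}\ne0.
\end{equation}
At a given point, choose coordinates in which
$\kappa=i\sum dz_\mu\wedge d\bar z_\mu$, and write
$\pi^r=\sum v_I\,\partial/\partial z_I$. Then $a$ is a universal
constant times $\sum v_I\,d\bar z_I$. Hence the first integrand in
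\eqref{eq:pairing} is a constant times
$\langle\sigma,\pi^r\rangle\kappa^n$. The holomorphic function
$\langle\sigma,\pi^r\rangle$ is therefore a nonzero constant, and we can
rescale $\sigma$.
\end{proof}

\subsection{Localization}\label{ssec:loc}

Let $Y$ be a normal projective variety of dimension $d=2r+q$, let
$g:Y\to X$ be a finite morphism, and let $W\subsetneq Y$ be a closed
subset. We assume that $Y^\circ=Y\setminus W$ is smooth and is equipped
with
\begin{itemize}
\item a Poisson structure $\pi_Y$ of constant rank $2r$, for which
$g|_{Y^\circ}$ is a Poisson morphism, and
\item a nowhere vanishing regular $d$-form $\Omega$ that is invariant
under local Hamiltonian flows.
\end{itemize}
Let $\rho:M\to Y$ be a projective resolution that is an isomorphism over
$Y^\circ$ and such that $E=\rho^{-1}(W)$ is a simple normal crossing
divisor. We identify $M\setminus E$ with $Y^\circ$, and we use the same
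symbol for a form on $X$ and for its pullback under $h=g\circ\rho$. The
form $\Omega$ is meromorphic on $M$. We make no assumption on the order
of its poles.

Define a holomorphic $q$-form $\theta$ on $Y^\circ$ by requiring that
\begin{equation}\label{eq:theta}
 \eta\wedge\theta=\langle\eta,\pi_Y^r\rangle\,\Omega
\end{equation}
for all $(2r,0)$-forms $\eta$. Since $g$ is a Poisson morphism,
\begin{equation}\label{eq:key}
 \kappa^{2r}\wedge\theta=a\wedge\Omega\quad\text{ on }Y^\circ.
\end{equation}

\begin{lemma}\label{lem:theta}
The form $\theta$ is closed. The form
$i^{q^2}\kappa^{2r}\wedge\theta\wedge\bar\theta$ is nonnegative on
$Y^\circ$, and positive on a dense open subset. If $\dim W\le2r-2$, then
$\theta$ extends holomorphically to $M$.
\end{lemma}

\begin{proof}
Since the rank is constant, there are local coordinates $(x,y,t)$ on
$Y^\circ$ in which
$\pi_Y=\sum_{\mu=1}^r\partial/\partial x_\mu\wedge\partial/\partial y_\mu$.
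The vector fields $\partial/\partial x_\mu$ and
$\partial/\partial y_\mu$ are Hamiltonian, so the coefficient of
$\Omega$ depends only on $t$. Thus
$\theta=u(t)\,dt_1\wedge\dots\wedge dt_q$ with $u$ nowhere zero, and
$\theta$ is closed. The pullback of $\kappa$ is semipositive, and it is
positive where the finite map $g$ is an immersion. This gives the second
statement.

If $\dim W\le2r-2$, then $W$ has codimension at least $q+2$. Hence
$\theta$ extends to the smooth locus of $Y$. Since $W$ contains the
singular locus, Theorem~\ref{thm:flenner} applies.
\end{proof}

\begin{theorem}\label{thm:current}
Assume that $\theta$ extends holomorphically to $M$ and that
$a=\dbar\beta$ for a smooth $(0,2r-1)$-form $\beta$ on $X$. Let
$\chi_\epsilon$ be as in Section~\ref{ssec:res}, and define $c_\epsilon$
by \eqref{eq:Ceps}. Then
\[
 c^{\Res}=\lim_{\epsilon\to0}c_\epsilon
\]
exists as a current on $M$, is independent of $\chi_\epsilon$, and has
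support on $E$. It represents the nonzero class
$c_1(h^*L)^{2r}\cdot[i^{q^2}\theta\wedge\bar\theta]$. Moreover,
$\dim W\ge2r-1$.
\end{theorem}

\begin{proof}
The form $\chi_\epsilon\beta\wedge\Omega\wedge\bar\theta$ is smooth on
$M$ and has bidegree $(d,d-1)$, so $\dbar$ acts on it as the exterior
derivative. Hence $c_\epsilon$ represents the stated class, and by
Lemma~\ref{lem:theta},
\begin{equation}\label{eq:mass}
 \int_Mc_\epsilon
 =\int_Mi^{q^2}\kappa^{2r}\wedge\theta\wedge\bar\theta>0.
\end{equation}
Since $\theta$ is closed, $\dbar(\Omega\wedge\bar\theta)=0$ on
$Y^\circ$. Using \eqref{eq:key} and the fact that $\beta$ has odd
degree, we get
\[
 c_\epsilon=i^{q^2}(1-\chi_\epsilon)\,
 \kappa^{2r}\wedge\theta\wedge\bar\theta
 +i^{q^2}\beta\wedge\dbar\chi_\epsilon\wedge\Omega\wedge\bar\theta .
\]
The first term tends to zero by dominated convergence. The forms $\beta$
and $\bar\theta$ are smooth on $M$, so Lemma~\ref{lem:dimprinciple}
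gives
\begin{equation}\label{eq:cres}
 c^{\Res}=i^{q^2}\beta\wedge R\wedge\bar\theta,\qquad
 R=\lim_{\epsilon\to0}\dbar\chi_\epsilon\wedge\Omega .
\end{equation}
This current is independent of $\chi_\epsilon$ and has support on $E$.
By \eqref{eq:mass} it represents the stated class and is nonzero.

If $\dim W\le2r-2$, then $\dim h(E)<2r-1$, and so $\beta\wedge R=0$ by
Lemma~\ref{lem:dimprinciple}. This is impossible by \eqref{eq:cres}.
\end{proof}

\begin{corollary}\label{cor:small}
If $\dim W\le 2r-2$, then there is a holomorphic $2r$-form $\sigma$ on
$X$ with $\langle\sigma,\pi^r\rangle=1$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:theta}, $\theta$ extends to $M$. By
Theorem~\ref{thm:current}, $a$ cannot be $\dbar$-exact. Now apply
Lemma~\ref{lem:hodge}.
\end{proof}

\section{The dimension of the degeneracy loci}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
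The variety $Z$ is projective, since it is finite over $X$. As $g$ is a
Poisson morphism, $g(D_{2k}(Z))\subseteq D_{2k}(X)$, so the first
assertion in (i) implies the second. If $\sigma$ is as in (ii), then
$\pi^r$ has no zeros, so $D_{2k}(X)=\emptyset$. Furthermore, the
contraction of $\sigma$ with $\pi^{r-1}$ is then a nonzero holomorphic
$2$-form. It thus suffices to assume that $\dim D_{2k}(Z)\le2k$ and to
construct $\sigma$.

Among the closed Poisson subvarieties of $Z$ that are not contained in
$D_{2k}(Z)$, choose one of the smallest dimension and call it $V$. Put
$V^\circ=V\setminus D_{2k}(Z)$. If $V^\circ$ had a nonempty proper
closed Poisson subset, then the closure of one of its components would
contradict the choice of $V$. Hence $V^\circ$ is minimal. By
Theorem~\ref{thm:volume}, it is smooth, has constant rank
$2r\ge2k+2$, and carries a nowhere vanishing invariant regular section
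$\Psi$ of $K_{V^\circ}^{\otimes m}$.

The $m$th roots of $\Psi$ in the total space of $K_{V^\circ}$ form a
finite \'etale cover of $V^\circ$. Let $Y^\circ$ be one of its connected
components, equipped with the lifted Poisson structure. It carries a
tautological nowhere vanishing regular form $\Omega$ of top degree,
whose $m$th power is the pullback of $\Psi$. The Lie derivative of
$\Omega^{\otimes m}$ along a local Hamiltonian vector field is zero, and
hence so is that of $\Omega$.

Let $\nu:Y\to V$ be the normalization of $V$ in the function field of
$Y^\circ$, and put $W=\nu^{-1}(V\cap D_{2k}(Z))$. Then
$Y\setminus W=Y^\circ$, and the finite morphism $g\circ\nu:Y\to X$ puts
us in the situation of Section~\ref{ssec:loc}. Since
\[
 \dim W\le\dim D_{2k}(Z)\le2k\le2r-2,
\]
Corollary~\ref{cor:small} provides $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fano}]
By Kodaira vanishing and Hodge symmetry, $H^0(X,\Omega_X^2)=0$. Thus
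alternative (i) in Theorem~\ref{thm:general} holds for the inclusion
$Z\to X$. Taking $Z=X$ gives \eqref{eq:bondal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
If $k\ge p$, then $D_{2k}(X)=X$, so we may assume that $k<p$. Cases (a)
and (b) then follow directly from Theorem~\ref{thm:general}. In case
(c), consider on $P=X\times\C^{n-2p}$ the bivector field
\[
 \pi_P=\pi+\sum_{\mu=1}^{n-2p}\xi_\mu\wedge
 t_\mu\frac{\partial}{\partial t_\mu}.
\]
It is Poisson, since the $\xi_\mu$ commute and preserve $\pi$. Its top
exterior power is a nonzero constant times
\[
 t_1\cdots t_{n-2p}\;\xi_1\wedge\dots\wedge\xi_{n-2p}\wedge\pi^p\wedge
 \frac{\partial}{\partial t_1}\wedge\dots\wedge
 \frac{\partial}{\partial t_{n-2p}},
\]
so $P$ is log symplectic. The submanifold $Z=X\times\{0\}$ is Poisson,
with induced structure $\pi$, and Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:families}]
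The condition that an anticanonical section is nonzero with a reduced
divisor is open. Hence the fibres over a dense open subset of the base
are log symplectic, and they satisfy \eqref{eq:bondal} by
Theorem~\ref{thm:fano}. The loci $D_{2k}$ of the fibres form a closed
subset of the total space, which is proper over the base. By upper
semicontinuity of the fibre dimension, the set of points of the base
where $\dim D_{2k}\ge2k+1$ is closed, and so it is the whole base.
\end{proof}

\section{Two examples}\label{sec:examples}

The first example is well known. It shows that the bound in
Theorem~\ref{thm:fano} cannot be improved.

\begin{example}\label{ex:toric}
On $X=\PP^{2p}$, let $\pi$ be given in affine coordinates by
\[
 \pi=\sum_{\mu<\nu}\lambda_{\mu\nu}\,
 z_\mu\frac{\partial}{\partial z_\mu}\wedge
 z_\nu\frac{\partial}{\partial z_\nu},
\]
with generic constants $\lambda_{\mu\nu}$. The divisor of $\pi^p$ is the
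sum of the coordinate hyperplanes, so $\pi$ is log symplectic. On a
torus orbit of dimension $d$ its rank is $2\lfloor d/2\rfloor$. Hence,
for $k<p$, the locus $D_{2k}(X)$ is the union of the coordinate
subspaces of dimension $2k+1$. A torus orbit of dimension $2k+2$ is a
minimal Poisson subvariety, and the form $\Omega$ on it is a constant
times the torus invariant volume form. Here $r=k+1$, $\theta$ is
constant, and $c^{\Res}$ is supported on the boundary of the orbit,
which has dimension exactly $2r-1$.
\end{example}

The second example shows that a double component of the degeneracy
divisor is enough to destroy Theorem~\ref{thm:volume}.

\begin{example}\label{ex:airy}
On $\C^4$, with coordinates $(w,x,t,z)$, let
\[
 v=\frac{\partial}{\partial x}+(t^2+x)\frac{\partial}{\partial t}
 +2tz\frac{\partial}{\partial z}
 \quad\text{ and }\quad
 \pi=\frac{\partial}{\partial w}\wedge v
 +z^2\frac{\partial}{\partial t}\wedge\frac{\partial}{\partial z}.
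\]
The commuting vector fields $\partial/\partial w$ and $v$ both preserve
the second term, so $\pi$ is Poisson. Its Pfaffian is $z^2$. The
hyperplane $Y=\{z=0\}$ is a Poisson subvariety of constant rank $2$.

A nonempty proper closed Poisson subset of $Y$ would give an algebraic
solution of the Riccati equation $t'=t^2+x$. Every solution has the form
$-u'/u$, where $u''=-xu$, and is thus meromorphic on $\C$. An algebraic
solution would therefore be rational. But for a rational function $t$,
the function $t'-t^2$ is either bounded at infinity or has a pole of
even order there, so it cannot equal $x$. Hence $Y$ is minimal.

A nowhere vanishing regular section of $K_Y^{\otimes m}$ is a constant
times $(dw\wedge dx\wedge dt)^{\otimes m}$. The Hamiltonian vector field
$H_w=v$ has divergence $2t$ on $Y$, so no such section is invariant.
\end{example}

\end{document}
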